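\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{The second Chern class and rational curves\\ on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
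We prove a Miyaoka--Mori theorem for the second Chern class: on a projective holomorphic symplectic manifold, a surface on which $c_2$ is negative lies in a union of rational curves of bounded degree. It follows that $c_2$ is non-negative on every surface through a very general point, and that non-uniruled Lagrangian submanifolds satisfy $c_1^2\le 2c_2$.
\end{abstract}

\section*{Introduction}

If the canonical class of a projective manifold is negative on a curve, then every point of that curve lies on a rational curve \cite{mori,MM}. This gives a geometric explanation for any failure of the canonical class to be nef. In codimension two such explanations are hard to come by. Nef classes need not be pseudoeffective \cite{delv}, and there is little control over the deformations of an arbitrary surface.

The second Chern class of a hyperk\"ahler manifold is a basic test case. Ottem \cite{ottem} showed that on the variety of lines of a very general cubic fourfold it lies in the interior of the nef cone, although it is not big. His argument uses that the classes of surfaces span a space of dimension two. In general $c_2$ is not nef: it has degree $-3$ on a plane in a hyperk\"ahler fourfold. In this paper we prove that rational curves are present whenever nefness fails, in every dimension and for every deformation type.

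\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety with a holomorphic symplectic form, and let $H$ be a very ample divisor. Let $S\subset X$ be an irreducible surface with $c_2(X)\cdot S<0$. Then every point of $S$ lies on a rational curve $R\subset X$ with
$$
H\cdot R\ \le\ 4(\dim X+1)\,\frac{H^2\cdot S}{-c_2(X)\cdot S}.
$$
In particular, $c_2(X)$ is non-negative on every surface through a very general point of $X$.
\end{theorem}

For complete intersections of ample divisors, the inequality $c_2(X)\cdot S\ge0$ goes back to Yau \cite{yau} and Miyaoka \cite{miyaoka}. Later extensions, such as \cite{RT,IJZ}, also pair $c_2$ with products of $(1,1)$-classes. These results rest on semistability or semipositivity of the cotangent bundle. Neither is available on an arbitrary subvariety, even a moving one: the tangent bundle of a projective K3 surface is unstable on some covering family of curves \cite[\S7]{BDPP}.

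Theorem \ref{main} has a consequence whose statement does not involve surfaces in $X$. Lagrangian submanifolds satisfy an inequality stronger than that of Miyaoka--Yau.

\begin{theorem}\label{lagr}
Let $Y$ be a smooth projective variety of dimension $n\ge2$ with a Lagrangian immersion into a projective holomorphic symplectic manifold. If $Y$ is not uniruled, then
$$
\big(2c_2(Y)-c_1(Y)^2\big)\cdot A_1\cdots A_{n-2}\ \ge\ 0
$$
for all nef divisors $A_i$ on $Y$. In particular, $\PP^2$ is the only surface of positive signature admitting such an immersion.
\end{theorem}

The constant $2$ is optimal. For earlier restrictions on the topology of general Lagrangian surfaces, see \cite{mboro}. Finally, for the deformation type of the varieties of lines, we can say exactly when $c_2$ is nef.

\begin{theorem}\label{k32}
Let $X$ be a projective fourfold of $K3^{[2]}$-type. Then $c_2(X)$ is nef if and only if $X$ contains no surface isomorphic to $\PP^2$.
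\end{theorem}

The proof of Theorem \ref{main} starts as Mori's does, by reducing modulo $p$ and composing $S\to X$ with a high power of Frobenius. Let $h^i$ be the dimensions of the cohomology groups of the pulled back tangent bundle. Riemann--Roch gives $h^0-h^1+h^2\gg0$, and the symplectic form makes $h^0$ and $h^2$ equal to leading order. Hence $2h^0>h^1$, whereas deformation theory asks for $h^0>h^1$. The main point is to recover this factor of two. We sweep out $S$ by a pencil of curves. If these curves do not deform, then their deformation spaces form a family of fat points over $\PP^1$. The obstructions vanish to second order, and a weighted count of functions on the fat points turns this into the opposite inequality $h^1\ge 2h^0$, up to a controlled error.

\section{Preliminaries}

We work over $\CC$ unless another field is specified. Surfaces are irreducible and may be singular. A class of codimension two is \emph{nef} if its degree on every surface is non-negative.

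\subsection{Symplectic manifolds}

A \emph{symplectic manifold} will mean a smooth projective variety $X$ with a non-degenerate holomorphic two-form $\omega$. Then $T_X\simeq\Omega_X$ and $K_X$ is trivial, so $X$ is not uniruled. We call $X$ \emph{hyperk\"ahler} if it is simply connected and $H^{2,0}(X)=\CC\omega$. In that case $q_X$ denotes the Beauville--Bogomolov form on $H^2(X,\RR)$. It is positive definite on the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. On the orthogonal complement $H^{1,1}(X,\RR)$ it has exactly one positive direction, and it is positive on ample classes.

Let $\dim X=2n$. On a subvariety $Y\subset X$, the generic rank of $\omega$ is at least $2(\dim Y-n)$. The subvariety is \emph{coisotropic} if equality holds, and \emph{Lagrangian} if moreover $\dim Y=n$.

\subsection{Rational curves of bounded degree}

Let $X$ be a projective variety over an algebraically closed field, with an ample divisor $H$. We write $R_\delta(X)$ for the union of the rational curves of $H$-degree at most $\delta$. This is a closed subset, since these curves form a bounded family and specialize to unions of rational curves. If $X$ is a complex symplectic manifold, then $R_\delta(X)\ne X$ for all $\delta$.

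We will use bend-and-break in the following form, which holds in any characteristic; see \cite{MM} and \cite[Proposition 3.5]{debarre}.

\begin{lemma}[Miyaoka--Mori]\label{bb}
Let $g:C\to X$ be a non-constant morphism from a smooth projective curve, and let $\Sigma\subset C$ be a non-empty finite set. Suppose that the scheme of morphisms $C\to X$ agreeing with $g$ on $\Sigma$ has positive dimension at $[g]$. Then $g(\Sigma)$ meets $R_\delta(X)$, where $\delta=2\deg(g^*H)/|\Sigma|$.
\end{lemma}

\section{Families of fat points}

In this section the ground field is algebraically closed of any characteristic, and $B=\PP^1$. For a vector bundle $V=\bigoplus\O(v_u)$ on $B$ we have
$$
\chi(V(-1))=\deg V,\qquad h^0(V(-1))=\sum_u\max(v_u,0).
$$

Let $M\to B$ be a smooth separated morphism of finite type with a section $\sigma$. Let $Z\subset M$ be a closed subscheme containing $\sigma(B)$, with ideal sheaf $I$. We define two vector bundles on $B$:
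$$
T=\sigma^*T_{M/B},\qquad V=\mathcal{H}om(\sigma^*I,\O_B).
$$
Thus $V^\vee$ is $\sigma^*I$ modulo torsion. Differentiation gives a map $T\to V$. Its kernel $T_Z$ is a subbundle of $T$, whose generic fiber is the Zariski tangent space at $\sigma$ of the generic fiber of $Z\to B$.

\begin{proposition}\label{fat}
If $\sigma(B)$ is an irreducible component of $Z$, then
$$
\deg T+h^0(T_Z(-1))\ \le\ h^0(V(-1)).
$$
\end{proposition}

\begin{proof}
We may assume that $T$ has rank $r>0$. Let $\fm$ be the ideal of $\sigma(B)$, so that $\fm/\fm^2=T^\vee$. Let $F\subset T_Z$ be the sum of the summands of positive degree, let $a$ be its rank, and put $G=T/F$. We have to show that
\begin{equation}\label{goal}
2\deg F+\deg G\ \le\ h^0(V(-1)).
\end{equation}
Let $\fa$ be the kernel of $\fm\to T^\vee\to F^\vee$. Since $F\subset T_Z$, we have $I\subset\fa$. We regard $P_l=\O_M/\fa^l$ as a coherent sheaf on $B$, and estimate its degree in two ways as $l\to\infty$.

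\medskip\noindent\emph{Step 1: the degree in terms of the coordinates.}
Locally on $B$, the completion of $\O_M$ along $\sigma$ is $\O_B[[y_1,\dots,y_a,z_1,\dots,z_{r-a}]]$, where the $z_j$ induce a basis of $G^\vee\subset T^\vee$. In these coordinates $\fa=(y)^2+(z)$. So $P_l$ is locally free, with basis the monomials $y^\alpha z^\beta$ such that $|\alpha|+2|\beta|<2l$. Filtering first by the powers of $\fm$ and then by the powers of $G^\vee$, we get a global filtration of $P_l$ with graded pieces
$$
\Sym^iF^\vee\otimes\Sym^jG^\vee,\qquad i+2j<2l.
$$
Split $F$ and $G$ into line bundles. The rank $\rho(l)$ and the degree of $P_l$ then become sums over the lattice points of $l\Delta$ minus one facet, where $\Delta\subset\RR^r$ is the simplex with vertices $0,2e_1,\dots,2e_a,e_{a+1},\dots,e_r$. Its barycenter is $\frac1{r+1}(2,\dots,2,1,\dots,1)$. Writing $\nu$ for its volume, we find $\rho(l)=\nu l^r+O(l^{r-1})$ and
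\begin{equation}\label{first}
\deg P_l=-\frac{\nu\, l^{r+1}}{r+1}\,(2\deg F+\deg G)+O(l^r).
\end{equation}

\medskip\noindent\emph{Step 2: a lower bound in terms of the equations.}
Let $K$ be the function field of $B$, and let $\Lambda$ be the local ring of $M$ at the generic point of $\sigma(B)$. By hypothesis, $\fm^c\Lambda\subset I\Lambda$ for some $c\geq 1$. Filter $P_l$ by the images of the ideals
$$
I^j\fm^i+I^{j+1},\qquad j\ge0,\quad 0\le i\le c,
$$
in the lexicographic order of $(j,i)$. The filtration is finite because $I^l\subset\fa^l$. The graded pieces with $i=c$ are torsion sheaves on $B$. For $i<c$, the graded piece modulo torsion is a quotient of $\Sym^jV^\vee\otimes\Sym^iT^\vee$. Let $Q$ be the direct sum of all the graded pieces modulo torsion. It has rank $\rho(l)$, and $\deg Q\le\deg P_l$.

Choose splittings, independent of $l$,
$$
V=\bigoplus_u\O(v_u),\qquad \bigoplus_{i<c}\Sym^iT^\vee=\bigoplus_\lambda\O(w_\lambda).
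$$
Then $Q$ is a quotient of the direct sum of the line bundles $\O(w_\lambda-\sum_u\alpha_uv_u)$, indexed by pairs $(\alpha,\lambda)$ with $\alpha=(\alpha_u)$ a multi-index. Choose a set $\mathcal B$ of $\rho(l)$ such pairs giving a basis of the generic fiber of $Q$. The sum of the corresponding line bundles injects into $Q$ with torsion cokernel, so
\begin{equation}\label{basis}
\deg P_l\ \ge\ \sum_{(\alpha,\lambda)\in\mathcal B}\Big(w_\lambda-\sum_u\alpha_uv_u\Big).
\end{equation}

It remains to bound the exponents $\alpha_u$. Lift generators of the generic fibers of $\O(-v_u)$ and $\O(w_\lambda)$ to elements $s_u\in I\Lambda$ and $x_\lambda\in\fm^i\Lambda$, for the appropriate $i$. The products $s^\alpha x_\lambda$ with $(\alpha,\lambda)\in\mathcal B$ form a $K$-basis of $\Lambda/\fa^l\Lambda$, because they induce a basis of its associated graded space. Those with $\alpha_u\ge t$ lie in the ideal generated by $s_u^t$. Since $s_u\in\fa\Lambda$, this ideal is a quotient of $\Lambda/\fa^{l-t}\Lambda$ for $t<l$, and is zero for $t\ge l$. Hence for each $u$,
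$$
\sum_{(\alpha,\lambda)\in\mathcal B}\alpha_u
=\sum_{t\ge1}\#\{(\alpha,\lambda)\in\mathcal B:\alpha_u\ge t\}
\le\sum_{t=1}^{l-1}\rho(l-t)=\frac{\nu\, l^{r+1}}{r+1}+O(l^r).
$$
In \eqref{basis}, the $w_\lambda$ contribute $O(l^r)$ in total, and the terms with $v_u\le0$ contribute non-negatively. Therefore
$$
\deg P_l\ \ge\ -\frac{\nu\, l^{r+1}}{r+1}\sum_u\max(v_u,0)+O(l^r).
$$
Comparing with \eqref{first} gives \eqref{goal}.
\end{proof}

\begin{remark}
Equality holds when $M$ is the total space of $\O(d)$, $d\ge0$, and $Z$ is the doubled zero section. Here $T=T_Z=\O(d)$ and $V=\O(2d)$. The term $h^0(T_Z(-1))$ is what the proposition adds to a count of parameters, and it is the source of the factor two below. Computing the average weight of a monomial basis is a standard device in geometric invariant theory \cite{mumfordgit} and in Diophantine approximation \cite{FW}.
\end{remark}

\section{Bend-and-break for surfaces}

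\subsection{Deforming the curves in a pencil}

The next result holds over any algebraically closed field and needs no symplectic form.

\begin{proposition}\label{two}
Let $X\subset \PP$ be a smooth closed subvariety of a projective space, with hyperplane class $H$. Let $g:S\to X$ be a finite morphism from a normal projective surface, and let $A$ be a very ample divisor on $S$. Assume that
\begin{itemize}
\item[\rm(i)] $H^1(S,\O(g^*H-A))=0$ and $H^2(S,\O(g^*H-2A))=0$;
\item[\rm(ii)] $g(S)\not\subset R_\delta(X)$, where $\delta=2(g^*H\cdot A)/A^2$.
\end{itemize}
Then
$$
2\,h^0(S,g^*T_X(-A))\ \le\ h^1(S,g^*T_X(-A))+h^2(S,\O(-A)).
$$
\end{proposition}

\begin{proof}
Choose a general pencil $\{C_b\}_{b\in B}$ in $|A|$. Its general member is smooth and irreducible. Its base scheme $\Sigma$ consists of $A^2$ distinct smooth points of $S$, and by (ii) none of them is mapped into $R_\delta(X)$. Blowing up $\Sigma$ gives a flat morphism $\pi:\tilde S\to B$ with fibers $C_b$. The exceptional divisor $E$ is a disjoint union of sections of $\pi$. We omit pullbacks from $S$ to $\tilde S$ in the notation.

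For a vector bundle $\mathcal F$ on $S$, put $\mathcal F'=\pi_*(\mathcal F(-E))$. Since $\O(-E)\otimes\pi^*\O(-1)=\O(-A)$, we have
\begin{equation}\label{push}
h^0(B,\mathcal F'(-1))=h^0(S,\mathcal F(-A)).
\end{equation}
We will apply Proposition \ref{fat} to the deformations of the maps $g|_{C_b}$ which fix $\Sigma$.

\medskip\noindent\emph{The ambient space.}
Consider the $B$-scheme $\Hom_B(\tilde S,\PP\times B;g|_E)$ of morphisms $C_b\to\PP$ agreeing with $g$ on $\Sigma$. The map $g$ defines a section $\sigma$. By (i), we have $H^1(C_b,\O(g^*H-A))=0$ for every $b$. The Euler sequence then gives
$$
H^1(C_b,g^*T_\PP(-E))=0.
$$
This group is the obstruction space, so the scheme is smooth over $B$ on an open neighbourhood $M$ of $\sigma(B)$; see \cite[II.1.7]{kollar}. Its relative tangent bundle along $\sigma$ is $T=(g^*T_\PP)'$. The same vanishing shows that $R^1\pi_*(g^*T_\PP(-E))=0$, and hence
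\begin{equation}\label{degT}
\deg T=\chi(B,T(-1))=\chi(S,g^*T_\PP(-A)).
\end{equation}

\medskip\noindent\emph{The subscheme.}
Let $Z\subset M$ be the closed subscheme of morphisms which factor through $X$, and let $I$ be its ideal. By Lemma \ref{bb} and the choice of $\Sigma$, the point $\sigma(b)$ is isolated in the fiber $Z_b$ for general $b$. So $\sigma(B)$ is an irreducible component of $Z$. Moreover $T_Z=(g^*T_X)'$, since these are saturated subsheaves of $T$ with the same generic fiber.

\medskip\noindent\emph{The equations.}
Let $N$ be the normal bundle of $X$ in $\PP$. We claim that $V=\mathcal{H}om(\sigma^*I,\O_B)$ injects into $(g^*N)'$.

Let $p:\tilde S\times_BM\to M$ be the projection, and let $e:\tilde S\times_BM\to\PP$ be the universal morphism. Since $e$ maps $p^{-1}(Z)$ into $X$ and $p$ is flat, we get a map
$$
e^*I_X\longrightarrow I\cdot\O_{\tilde S\times_BM}=p^*I.
$$
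It restricts to zero on $E\times_BM$, because each component of this divisor is a section of $p$ on which $e$ is constant with value in $X$. Restricting to $p^{-1}(\sigma(B))=\tilde S$, we obtain a map $g^*N^\vee\to\pi^*V^\vee$ vanishing along $E$. Dualizing and pushing forward gives $V\to(g^*N)'$.

It suffices to check injectivity at the generic point. With $\Lambda$, $\fm$ and $K$ as in the proof of Proposition \ref{fat}, an element of the kernel is a linear form $\phi:I\Lambda/\fm I\Lambda\to K$. Let $J\subset I\Lambda$ be the ideal on which $\phi$ vanishes. Over $\Spec\Lambda$, the composition $e^*I_X\to p^*(I\Lambda/J)$ factors through restriction to the closed fiber, since $\fm$ kills the target. It is therefore zero, by the assumption on $\phi$. This says that over $\Spec(\Lambda/J)$ the morphism $e$ factors through $X$. By the definition of $Z$ we get $I\Lambda\subset J$, so $\phi=0$. This proves the claim.

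\medskip\noindent\emph{Conclusion.}
Proposition \ref{fat}, together with \eqref{push} and \eqref{degT}, now gives
$$
\chi(g^*T_\PP(-A))+h^0(g^*T_X(-A))\ \le\ h^0(g^*N(-A)).
$$
By the normal bundle sequence, the right hand side is at most
$$
h^0(g^*T_\PP(-A))-h^0(g^*T_X(-A))+h^1(g^*T_X(-A)).
$$
As $\chi\ge h^0-h^1$ on a surface, we obtain
$$
2h^0(g^*T_X(-A))\ \le\ h^1(g^*T_X(-A))+h^1(g^*T_\PP(-A)).
$$
The Euler sequence and (i) bound the last term by $h^2(S,\O(-A))$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $m=\dim X$, $d=H^2\cdot S$ and $\gamma=-c_2(X)\cdot S>0$. Let $\delta$ be the integer part of $4(m+1)d/\gamma$. Suppose that some point $x$ of the surface does not lie in $R_\delta(X)$.

From now on $f:S\to X$ denotes the normalization of the surface. The line bundle $L=f^*\O(H)$ is ample and globally generated, and we write $\mathcal F(j)=\mathcal F\otimes L^j$. Choose a smooth irreducible curve $C\in|L|$, and a finite linear projection $X\to\PP^m$ which is \'etale at the generic point of $f(C)$. If $U$ is the pullback of $T_{\PP^m}$ to $S$, we have
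\begin{equation}\label{U}
f^*T_X\hookrightarrow U,\qquad 0\to\O_S\to L^{\oplus(m+1)}\to U\to0,
\end{equation}
and the first map remains injective on $C$.

\medskip\noindent\emph{Reduction modulo $p$.}
Spread out these data, including $x$ and the isomorphism $T_X\simeq\Omega_X$, over a finitely generated subring of $\CC$. The scheme of non-constant morphisms $\PP^1\to X$ of degree at most $\delta$ sending $0$ to $x$ is of finite type over the base, and its generic fiber is empty. After shrinking the base and passing to a closed point, we may therefore assume that everything is defined over a finite field $\FF_{q_0}$ and that all the properties above hold over $\overline\FF_{q_0}$. In particular $S$ is normal, $d$ and $\gamma$ are unchanged, and $f(S)\not\subset R_\delta(X)$.

Let $q$ be a power of $q_0$, and let $\Phi:S\to S$ be the $q$-th power Frobenius endomorphism. It is finite of degree $q^2$, it maps $C$ onto itself, and $\Phi^*L=L^q$. Put
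$$
g=f\circ\Phi,\qquad \T=g^*T_X.
$$
In the estimates below, $q_0$ is fixed and $q\to\infty$.

\medskip\noindent\emph{Riemann--Roch and duality.}
We have $c_1(\T)=0$ and $c_2(\T)=-\gamma q^2$. Pulling a vector bundle back to a resolution of $S$ changes its Euler characteristic by a fixed multiple of its rank. So Riemann--Roch gives
\begin{equation}\label{RR}
\chi(\T(-j))=\gamma q^2+\tfrac m2\,dj^2+O(q)\qquad(0\le j\le q).
\end{equation}
The surface $S$ is Cohen--Macaulay, and its dualizing sheaf embeds in $L^c$ for some $c\ge0$. Since $\T\simeq\T^\vee$, Serre duality gives
\begin{equation}\label{dual}
h^2(\T(-j))\le h^0(\T(j+c)).
\end{equation}
Taking $j=0$ and using \eqref{U}, we find
$$
\chi(\T)\le2h^0(\T(c))\le 2h^0((\Phi^*U)(c))\le(m+1)dq^2+O(q).
$$
Thus $\gamma\le(m+1)d$. By the definition of $\delta$, we can choose $\epsilon$ with
\begin{equation}\label{eps}
\frac2{\delta+1}<\epsilon<\frac{\gamma}{2(m+1)d}\le\frac12 .
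\end{equation}

\medskip\noindent\emph{The contradiction.}
Let $t=\lceil\epsilon q\rceil$ and $\O(A)=L^t$. For large $q$ the divisor $A$ is very ample. Condition (i) of Proposition \ref{two} holds by Serre vanishing, because $q-2t\to\infty$. Condition (ii) holds because $2(g^*H\cdot A)/A^2=2q/t<\delta+1$. The proposition gives $h^1(\T(-t))\ge2h^0(\T(-t))-h^2(L^{-t})$. Combining this with \eqref{dual} and with $h^2(L^{-t})\le h^0(L^{t+c})$, we get
\begin{equation}\label{upper}
\chi(\T(-t))\ \le\ h^0(\T(t+c))-h^0(\T(-t))+\tfrac12dt^2+O(q).
\end{equation}

We bound the difference on the right by restricting to $C$. For $j\ge-t$ and $q$ large, the bundle $(\Phi^*U)(j)|_C$ has no $H^1$, as it is a quotient of a sum of copies of $L^{q+j}|_C$. So by \eqref{U},
$$
h^0(C,\T(j))\le h^0(C,(\Phi^*U)(j))=\big((m+1)q+mj\big)d+O(1).
$$
Summing over $j$, we obtain
$$
h^0(\T(t+c))-h^0(\T(-t))\le\sum_{j=-t+1}^{t+c}h^0(C,\T(j))\le2(m+1)dqt+O(q).
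$$
Now \eqref{RR} and \eqref{upper} give
$$
\gamma q^2+\tfrac{m-1}2\,dt^2\ \le\ 2(m+1)dqt+O(q).
$$
Dividing by $q^2$ and letting $q\to\infty$ yields $\gamma\le2(m+1)d\epsilon$, which contradicts \eqref{eps}.

This proves the first assertion. The second follows because, over $\CC$, the sets $R_\delta(X)$ form a countable collection of proper closed subsets. \qed

\medskip

In particular, every pullback of $T_X$ by a surjective morphism satisfies Bogomolov's inequality, whether or not it is semistable.

\begin{corollary}\label{pull}
Let $X$ be a symplectic manifold, and let $\mu:W\to X$ be a morphism from a projective variety of dimension $k\ge2$. Suppose that $\mu(W)$ is contained in no $R_\delta(X)$; for instance, $\mu$ is surjective. Then $\mu^*c_2(X)\cdot A_1\cdots A_{k-2}\ge0$ for all nef divisors $A_i$ on $W$.
\end{corollary}

\begin{proof}
By continuity and scaling we may assume that the $A_i$ are very ample. A very general complete intersection surface $S\subset W$ lies in none of the sets $\mu^{-1}(R_\delta(X))$. So $\mu_*[S]$ is either zero or a positive multiple of a surface contained in no $R_\delta(X)$, and Theorem \ref{main} applies.
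\end{proof}

\begin{remark}
The expectation that a self-dual obstruction space should count for half its dimension is familiar from the theory of sheaves on Calabi--Yau fourfolds \cite{BJ,OT}, and it suggested the statement of Theorem \ref{main}. The proof uses no virtual class. It does not show that the map $g$ itself deforms, only that its restrictions to curves do.
\end{remark}

\begin{remark}
Self-duality of $T_X$ is essential in \eqref{dual}, and we do not know whether Theorem \ref{main} holds for all Calabi--Yau manifolds. Nor do we know whether a symplectic manifold on which $c_2$ is not nef must contain a \emph{rational} surface with $c_2\cdot S<0$. On Fano manifolds, a link between positivity of the second Chern character and rational surfaces was found by de Jong and Starr \cite{dJS}.
\end{remark}

\section{Lagrangian submanifolds}

The rational curves in Theorem \ref{main} need not be contained in a given subvariety through $S$. For coisotropic subvarieties, Mumford's argument on two-forms \cite{mumford} keeps them inside.

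\begin{lemma}\label{coiso}
Let $X$ be a symplectic manifold and let $Y\subset X$ be a coisotropic subvariety. If $Y\subset R_\delta(X)$ for some $\delta$, then $Y$ is uniruled.
\end{lemma}

\begin{proof}
Let $\dim X=2n$. There are a smooth variety $D$ and a morphism $u:\PP^1\times D\to X$, non-constant on each fiber $\PP^1$, which maps $\{0\}\times D$ dominantly to $Y$. The closure $W$ of the image of $u$ contains $Y$. Every holomorphic two-form on $\PP^1\times D$ is pulled back from $D$. Hence $\omega$ has the same generic rank on $W$ as on $Y$, namely $2(\dim Y-n)$. This rank is at least $2(\dim W-n)$, so $W=Y$.
\end{proof}

\begin{corollary}
Let $Y$ be a coisotropic subvariety of a symplectic manifold $X$. If $Y$ is not uniruled, then $c_2(X)$ is non-negative on every surface through a very general point of $Y$. \qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{lagr}]
Let $\mu:Y\to X$ be the Lagrangian immersion. Its normal bundle is $\Omega_Y$, so
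\begin{equation}\label{c2lag}
\mu^*c_2(X)=2c_2(Y)-c_1(Y)^2.
\end{equation}
We claim that if $\mu(Y)$ is uniruled, then so is $Y$. Indeed, every local branch of $\mu(Y)$ is the image of a germ of $Y$, and hence is smooth. So the normalization of $\mu(Y)$ is smooth and $Y$ is a finite \'etale cover of it. Rational curves lift along such a cover, which proves the claim. The inequality now follows from Lemma \ref{coiso}, Corollary \ref{pull} and \eqref{c2lag}.

The signature of a surface is $\frac13(c_1^2-2c_2)$, so it is non-positive when $Y$ is not uniruled. A uniruled surface has $p_g=0$ and signature $2-b_2$, which is positive only for $\PP^2$.
\end{proof}

\begin{remark}
Equality holds for a product of curves $C_1\times\dots\times C_n$ in a product of K3 surfaces. So the constant $2$ cannot be improved, even when $K_Y$ is ample. The hypothesis that $Y$ is not uniruled is needed in every dimension. A smooth rational curve on a K3 surface gives a Lagrangian $\PP^n$ in the Hilbert scheme of $n$ points, and $2c_2-c_1^2$ has degree $-(n+1)$ on a plane in $\PP^n$.
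\end{remark}

\section{Fourfolds of $K3^{[2]}$-type}

Let $X$ be a hyperk\"ahler manifold. The inverse of the form $q_X$ is an element of $\Sym^2H^2(X,\QQ)$, and we write $q_X^\vee\in H^4(X,\QQ)$ for its image under cup product. If $X$ is a deformation of the Hilbert square of a K3 surface, then by \cite{ogrady}
\begin{equation}\label{c2q}
c_2(X)=\tfrac65\,q_X^\vee,\qquad c_2(X)\cdot x\cdot y=30\,q_X(x,y)\quad\text{for }x,y\in H^2(X,\RR).
\end{equation}
In general $c_2(X)$ is not proportional to $q_X^\vee$. When it is, the Hodge index theorem locates the negative surfaces more precisely than Theorem \ref{main} does.

\begin{lemma}\label{index}
Let $X$ be a projective hyperk\"ahler manifold, and let $S\subset X$ be a surface with $q_X^\vee\cdot S<0$. Then $S$ is contained in a prime divisor which is not nef.
\end{lemma}

\begin{proof}
Put $b(x,y)=\int_Sx\,y$. Let $h$ be a positive multiple of an ample class, with $q_X(h)=1$. Complete it to an orthogonal basis $h,e_1,e_2,\dots$ of $H^{1,1}(X,\RR)$ with $q_X(e_i)=-1$. The classes $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ contribute a positive multiple of $\int_S\omega\wedge\overline\omega\ge0$ to $q_X^\vee\cdot S$. By the Hodge index theorem on a resolution of $S$,
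$$
q_X^\vee\cdot S\ \ge\ b(h,h)-\sum_ib(e_i,e_i)\ \ge\ b(h,h)-\sum_i\frac{b(h,e_i)^2}{b(h,h)}\ =\ \frac{q_X(\xi)}{b(h,h)},
$$
where $\xi$ is the real divisor class defined by $q_X(\xi,\cdot)=b(h,\cdot)$.

Thus $q_X(\xi)<0$. So there is an integral divisor class $D$ in the positive cone with $D\cdot h\cdot S=q_X(D,\xi)<0$. Divisors in the positive cone are big \cite{huybrechts}, so a multiple of $D$ is effective. One of its components $E$ satisfies $E\cdot h\cdot S<0$. This divisor contains $S$ and is not nef.
\end{proof}

We also need the classification of extremal rays on a fourfold of $K3^{[2]}$-type \cite{HT,AV}. In the form stated in \cite[\S5]{AV}, the exceptional locus of the contraction of an extremal rational curve is either $\PP^2$ or a $\PP^1$-bundle over a K3 surface.

\begin{proof}[Proof of Theorem \ref{k32}]
A plane in $X$ is Lagrangian, and $c_2(X)$ has degree $-3$ on it by \eqref{c2lag}.

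Conversely, suppose that $X$ contains no plane and that $c_2(X)\cdot S<0$ for some surface $S$. By \eqref{c2q} and Lemma \ref{index}, $S$ lies in a prime divisor $E$ which is not nef. The cone and contraction theorems for the pair $(X,\epsilon E)$ give an extremal contraction whose exceptional locus lies in $E$. Since there is no plane, this locus is $E$, and $E$ is a $\PP^1$-bundle $\pi:E\to Q$ over a K3 surface.

Let $\tau=c_1(T_{E/Q})$. By adjunction the normal bundle of $E$ has class $-\tau$, so
$$
c_2(X)|_E=\pi^*c_2(Q)-\tau^2.
$$
The class $\tau^2=-\pi^*c_2(\pi_*T_{E/Q})$ is also pulled back from $Q$. Hence $c_2(X)|_E$ is numerically a multiple $\lambda\ell$ of the class $\ell$ of a fiber. For an ample class $h$, formula \eqref{c2q} gives
$$
\lambda\,(h\cdot\ell)=c_2(X)\cdot E\cdot h=30\,q_X(E,h)>0,
$$
so $\lambda>0$. The fibers cover $E$, so they meet every surface in $E$ non-negatively. Thus $c_2(X)\cdot S\ge0$, a contradiction.
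\end{proof}

\end{document}
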